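# The essential singularity of the pressure of the two dimensional Coulomb gas at the Berezinskii–Kosterlitz–Thouless transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Berezinskii–Kosterlitz–Thouless transition is known to affect the decay of correlations. In 1974 Kosterlitz predicted that it is also a singularity of the free energy, though one that no derivative detects. We prove this for the lattice Coulomb gas at small activity: a) the pressure has the same asymptotic power series on the two sides of the transition; b) this series diverges, and its $k$-th coefficient is asymptotic to $C(-1)^k\mathfrak b^{-2k}\Gamma(2k-\gamma)$ with $C\ne0$. Hence the pressure of neither phase continues analytically through the transition.

## 1. Introduction

The two dimensional Coulomb gas is a neutral system of charges $\pm1$ with logarithmic interaction, at activity $z$ and inverse temperature $\beta$. According to Berezinskii [1971] and Kosterlitz and Thouless [1973], a curve $\beta=\beta_c(z)$ issuing from $\beta=8\pi$, the BKT line, separates a plasma phase from a dipole phase. Kosterlitz [1974] described its neighbourhood by the renormalization group (RG) flow
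$$\dot s=-y^2,\qquad \dot y=-sy. \tag{1.1}$$
Here $s$ measures the excess of the effective inverse temperature over $8\pi$, and $y$ is the effective activity. The conserved quantity $t=s^2-y^2$ is proportional to $\beta-\beta_c$. For small $t<0$ the solution blows up after a time close to $\pi/\sqrt{-t}$. Three predictions follow.

a. At $\beta_c$, correlations decay as powers with logarithmic corrections.

b. For $\beta<\beta_c$, the correlation length is $\xi\approx\exp(\mathrm{const}/\sqrt{\beta_c-\beta})$.

c. The pressure has a singular part of order $\xi^{-2}$. It can be expanded to all orders at $\beta_c$, but it is not analytic there.

The last one is the statement that the BKT line is a phase transition in the thermodynamic sense.

The dipole phase was established by Fröhlich and Spencer [1981]. Dimock and Hurd [2000] treated it with the RG of Brydges and Yau [1990]. Falco [2012, 2013] constructed the BKT line at small activity, expressed the pressure on it as a convergent sum over scales, and proved prediction a for fractional charges. Recent preprints establish the universal critical coupling of the discrete Gaussian model, and predictions a and b for the XY model [OpenAI, 2026a,b,c]. For the XY model, D'Alimonte and Lammers [2026] proved that the free energy is analytic in the disordered phase.

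To our knowledge, the non-analyticity in prediction c has been verified only in exactly solved models, starting with the F model of Lieb [1967]. The difficulty is that the singular part is smaller than the error of every finite order calculation. No sign argument is available for its amplitude either. The amplitude predicted for the continuum gas by Zamolodchikov [1995] vanishes at infinitely many values of $\beta$ that accumulate at $8\pi$.

The aim of this paper is to prove the non-analyticity, and to find the exact rate of divergence of the series. We reduce the problem to the multipole thresholds $\beta=8\pi(1-\frac1{2n})$ of Gallavotti and Nicolò [1985], recently studied by Boursier and Serfaty [2025]. At the $n$-th threshold the $2n$-th Mayer coefficient has a logarithmic divergence. We show that a single holomorphic function $S(t)$ gives the amplitudes of these logarithms for $t>0$, and the large order Taylor coefficients at $\beta_c$ for $t<0$. We then compute the amplitudes exactly, which shows that $S$ does not vanish identically.

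Several ideas are borrowed. The RG is a variant of those of Dimock and Hurd [2000], Brydges [2009] and Falco [2012]; a holomorphic map on polymer activities is also used in [OpenAI, 2026b,c]. Recovering Stokes constants from an unfolding is a known principle of complex dynamics, see [Glutsyuk, 1999]. The values of the amplitudes are those predicted by Zamolodchikov. Our derivation of them combines the factorization of Kawai, Lewellen and Tye [1986], the quantum group structure of Coulomb integrals [Bazhanov et al., 1999], and a formula of Fendley, Lesage and Saleur [1995].

## 2. Definition and Results

We consider the model of [Falco, 2013]. On the torus $\Lambda=(\mathbb Z/5^N\mathbb Z)^2$ set
$$V_\Lambda(x)=\frac1{|\Lambda|}\sum_{p\ne0}\frac{e^{ipx}-1}{4-2\cos p_1-2\cos p_2},\qquad
Z_\Lambda(\beta,z)=\sum_{n\ge0}\frac{z^n}{n!}\sum_{\substack{x_i\in\Lambda,\ \sigma_i=\pm1\\ \sigma_1+\dots+\sigma_n=0}}e^{-\beta\sum_{i<j}\sigma_i\sigma_jV_\Lambda(x_i-x_j)}.$$
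The pressure is $P(\beta,z)=\limsup_{N\to\infty}|\Lambda|^{-1}\log Z_\Lambda$, and the free energy is $-P/\beta$. Our results hold equally for every other limit point.

Let $f_\Lambda(x)=\sqrt{2/|\Lambda|}\cos(2\pi x^{(1)}/5^N)$, and let $E_\Lambda$ be its eigenvalue for $-\Delta$. The inverse temperature divided by the dielectric constant is
$$\beta_\Lambda=\beta-\beta^2E_\Lambda^{-1}\Big\langle\Big(\sum_i\sigma_if_\Lambda(x_i)\Big)^2\Big\rangle .$$
We define the BKT line by the criterion of Kosterlitz and Thouless:
$$\beta_c(z)=\inf\{\beta:\ \liminf_{N\to\infty}\beta_\Lambda\ge8\pi\}. \tag{2.1}$$

**Theorem 2.1.** *There exist $z_0>0$ and an even integer $\gamma\ge0$ such that the following holds for $0<z\le z_0$.*

*a. The difference $\beta_c(z)-8\pi$ is positive and of order $z$, and $\beta_\Lambda\to8\pi$ at $\beta=\beta_c(z)$.*

*b. There are numbers $P_k$ such that, for every $r$ and for $\tau\to0$ from either side,*
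$$P(\beta_c+\tau,z)=\sum_{k<r}P_k\tau^k+O(|\tau|^r).$$

*c. There are $C(z)\ne0$ and $\mathfrak b(z)>0$ such that, as $k\to\infty$,*
$$P_k=C(z)\,(-1)^k\,\mathfrak b(z)^{-2k}\,\Gamma(2k-\gamma)\,(1+o(1)). \tag{2.2}$$
*Moreover $\mathfrak b(z)^2(\beta_c(z)-8\pi)\to32\pi^4$ as $z\to0$.*

*In particular, no function analytic at $\beta_c$ agrees with $P(\cdot,z)$ on an interval with endpoint $\beta_c$.*

**Remarks.**

a. Up to a power of $|\tau|$, the smallest term of the series is $\exp(-\mathfrak b/\sqrt{|\tau|})$. This is Kosterlitz's $\xi^{-2}$, including the leading constant given by (1.1).

b. The singularity is also seen from the dipole phase, where the correlation length is infinite. In this respect the theorem resembles that of Isakov [1984] for first order transitions. Here the $k$-th derivatives grow like $k!^3$, up to exponential factors.

c. We express $\gamma$ through a cubic coefficient of the RG flow, which we do not compute. The two-loop value of Amit, Goldschmidt and Grinstein [1980] corresponds to $\gamma=0$.

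d. The main step, Theorem 3.5, concerns any analytic family of interactions that crosses the critical surface near the Gaussian fixed point. We do not verify its hypothesis at large activity or for the XY model.

Constants $C,c$ may change from line to line, and $[\tau^k]$ denotes a Taylor coefficient.

## 3. Strategy of the Proof

### 3.1 Multiscale approach

We need an RG map that does not depend on the scale. We therefore work with continuum fields, and the lattice enters only through the initial condition.

Fix a radial $\mathsf u\in C_c^\infty(\{|x|<1\})$ with $\mathsf u(0)=1$, $\hat{\mathsf u}\ge0$ and $\hat{\mathsf u}(0)>0$. Set
$$\mathcal C_\ell(x)=4\int_1^\ell\mathsf u(x/r)\frac{dr}r,\qquad \hat{\mathcal C}_\ell(p)=8\pi\frac{v(p)-v(\ell p)}{p^2},\qquad v(p)=\frac1{2\pi}\int_{|p|}^\infty r\,\hat{\mathsf u}(r)\,dr .$$
The function $v$ is entire in $p^2$ and decays rapidly in every strip. Also $v(0)=1$, and $0\le v<1$ for real $p\neq0$.

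Let $L$ and $M$ be powers of $5$. On $\mathbb T_M=(\mathbb R/M\mathbb Z)^2$, let $\mathbb E_M$ refer to the sum $\varphi$ of a uniform constant $\theta\in\mathbb R/2\pi\mathbb Z$ and a Gaussian field with covariance $8\pi v(p)/p^2$ on the nonzero modes. In law, $\varphi=\varphi'(\cdot/L)+\zeta$. Here $\varphi'$ is the same field on $\mathbb T_{M/L}$, and $\zeta$ is independent with covariance $\mathcal C_L$. We write $\mathbb E$ for the average over $\zeta$.

### 3.2 Polymer gas representation

*Blocks* are the closed unit squares centred on $\mathbb Z^2$. A *polymer* $X$ is a finite union of blocks, and $|X|$ is their number. It is *small* if it is connected and $|X|\le4$. Its closure $\bar X$ is the least polymer with $L\bar X\supset X$.

Let $\chi_X$ be the indicator of the $\frac15$-neighbourhood of $X$, smoothed by a radial mollifier of radius $\frac1{10}$. Set
$$\|\varphi\|_X^2=\int\chi_X\sum_{r=1}^4|\nabla^r\varphi|^2,\qquad G(X,\varphi)=e^{\kappa\|\varphi\|_X^2}.$$
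The regulator $G$ increases with $X$ and factorizes over components.

An *activity* $K$ assigns to each connected $X$ a holomorphic function of the field on $X$. It is even, $2\pi$-periodic, and covariant under the symmetries of $\mathbb Z^2$. Activities form a complex Banach space $\mathcal B$ with norm
$$\|K\|=\sup A^{|X|}\,|K(X,\varphi+\psi)|/G(X,\varphi).$$
The supremum is over $X$, smooth real $\varphi$, and smooth complex $\psi$ with $\|\psi\|_{C^2(X)}<\mathfrak h$. The shift $\varphi\to\varphi+\pi$ defines an involution $\iota$ of $\mathcal B$.

The same definitions apply on $\mathbb T_M$, where $\varphi$ may be circle valued. There we put
$$Z_K(\varphi)=\sum_XK(X,\varphi),$$
with $K$ extended multiplicatively over components. Two activities supported on single blocks $B$ have a special role:
$$v_1=-\frac12\int_B(\nabla\varphi)^2,\qquad v_2=\frac2{a_0}\int_B\cos\varphi,\qquad a_0^2=\lim_{|x|\to\infty}\lim_{\ell\to\infty}|x|^4e^{\mathcal C_\ell(x)-\mathcal C_\ell(0)}.$$

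### 3.3 Properties of the RG map

**Theorem 3.1.** *Take $\kappa$ small and $\mathfrak h$ large, then $L$ large, then $A$ large. There are holomorphic maps $\mathcal R$ and $e$ from a ball about $0$ in $\mathcal B$ to $\mathcal B$ and $\mathbb C$. They vanish at $0$, preserve reality, and satisfy $\mathcal R\iota=\iota\mathcal R$ and $e\iota=e$. Their versions on large tori satisfy*
$$\mathbb E\,Z_K(\varphi(\cdot/L)+\zeta)=e^{(M/L)^2e(K)}Z_{\mathcal RK}(\varphi). \tag{3.1}$$
*The derivative $D\mathcal R(0)$ fixes $v_1$ and $v_2$. In an equivalent norm, it has norm at most $\frac12$ on an invariant complement of their span.*

We write $K_j=\mathcal R^jK_0$ and use two families of initial conditions. The *local family* is
$$K_0(b,z)(X)=\prod_{B\subset X}\big(e^{bv_1(B)+zv_2(B)}-1\big).$$
It is holomorphic near $(0,0)$ and describes a continuum gas at $\beta=8\pi g$, where $g=(1+8\pi b)^{-1}$. The *lattice family* is given by the next result.

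**Theorem 3.2.** *Let $\varepsilon$ be a small negative power of $5$. There are holomorphic functions $K_0(\beta,z)\in\mathcal B$ and $P^0(\beta)$ near $(8\pi,0)$, with $K_0(8\pi,0)\to0$ as $\varepsilon\to0$, that have the following property. If $\beta,z$ are real and $K_0,\dots,K_j$ lie in a fixed small ball, then*
$$P(\beta,z)=P^0(\beta)+\varepsilon^2\sum_{i<j}L^{-2i-2}e(K_i)+O(L^{-2j}). \tag{3.2}$$

The rigorous counterpart of (1.1) is a normal form of arbitrary order.

**Theorem 3.3.** *There is a real formal series $\eta(t)$ with the following property. For every $m\ge3$ there are real holomorphic coordinates $K=(x,K^\perp)$ near $0$, with $x=(s,y)$, in which $\iota$ reverses $y$ and fixes $s$. The image $(x',K'^\perp)$ of $K$ under $\mathcal R$ satisfies*
$$\begin{aligned}|x'-\Phi(x)|&\le C|y||x|^m+C(|x|+\|K^\perp\|)\|K^\perp\|,\\ \|K'^\perp\|&\le\tfrac23\|K^\perp\|+C|y||x|^m.\end{aligned} \tag{3.3}$$
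*Here $\Phi$ is the time one map of*
$$\dot s=-\frac{y^2}{1+\eta(t)s},\qquad \dot y=-\frac{sy}{1+\eta(t)s},\qquad t=s^2-y^2, \tag{3.4}$$
*with $\eta$ truncated at order $m$. To first order, $bv_1+zv_2$ has coordinates $s=-16\pi b\log L$, $y=4\pi z\log L$, $K^\perp=0$.*

By (3.3), for a large $C_1$ the cone $\mathcal K=\{\|K^\perp\|\le C_1|y||x|^m\}$ is preserved as long as $x$ is small.

The exact input concerns point charges on the unit torus. Let $G_{\mathbb T}$ be its Green function, normalized by $G_{\mathbb T}(x)+\frac1{2\pi}\log|x|\to0$ at $0$. For $0<g<\frac12$ define
$$\sum_{n\ge1}a_n(g)z^{2n}=\log\sum_{n\ge0}\frac{z^{2n}}{n!^2}\int e^{-8\pi g\sum_{i<j}\sigma_i\sigma_jG_{\mathbb T}(x_i-x_j)}\,dx_1\cdots dx_{2n}, \tag{3.5}$$
with $n$ charges of each sign. Put $g_n=1-\frac1{2n}$ and $\alpha=4n(g_n-g)$.

**Theorem 3.4.** *For odd $n\ge3$, the function $a_n$ continues meromorphically, and $r_n=\lim_{g\to g_n}\alpha\,a_n(g)$ satisfies*
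$$|r_n|=\frac2{\pi n}\binom{-1/2}{n-1}^2\Big(\frac{\pi\Gamma(1-g_n)}{\Gamma(g_n)}\Big)^{2n}.$$
*In particular $|r_n|=(C+o(1))\,n^{-2}(2\pi n)^{2n}$ with $C>0$.*

Finally, write the solutions of (1.1) as
$$x^+(t,\sigma)=\Big(\sqrt t\coth(\sqrt t\,\sigma),\ \frac{\sqrt t}{\sinh(\sqrt t\,\sigma)}\Big).$$

**Theorem 3.5.** *The number $\gamma=1+2\eta(0)\log L$ is a nonnegative even integer. Take $m$ large and then $\Sigma$ large. Let $K(\beta)\in\mathcal K$ be a real holomorphic family with $x=x^+(t(\beta),\sigma(\beta))$ and $|\sigma-\Sigma|\le\Sigma/10$. Assume that $t(\beta)$ is a biholomorphism onto $\{|t|<(2\Sigma)^{-2}\}$, increasing on the real axis.*

*Then there is a real $\beta_*$ with $\mathcal R^jK(\beta_*)\to0$. The first $j$ iterates are defined and small for $|\beta-\beta_*|\le c(\Sigma+j)^{-2}$. For some $C\ne0$,*
$$\sum_{j\ge0}L^{-2j}[\tau^k]\,e(\mathcal R^jK(\beta_*+\tau))=(C+o(1))\Big(\frac{-\mathfrak a}{(2\pi\log L)^2}\Big)^k\Gamma(2k-\gamma). \tag{3.6}$$
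*As $\Sigma\to\infty$, one has $\mathfrak a/t'(\beta_*)\to1$ and $\Sigma^2t(\beta_*)\to0$.*

Theorems 3.1, 3.3 and 3.4 are proved in Sections 4, 5 and 6. Theorem 3.2 is proved in Appendix A. Sections 7 and 8 prove Theorem 3.5 and deduce Theorem 2.1.

## 4. Renormalization Group Map

### 4.1 Regulators

**Lemma 4.1.** *For $\kappa$ small, independently of $L$, one has $\mathbb E\,G(X,\varphi(\cdot/L)+\zeta)\le L^{|X|}G(\bar X,\varphi)$.*

*Proof.* By iteration it suffices to treat $L=5$. Put $f=\varphi(\cdot/5)$ and $X^+=\operatorname{supp}\chi_X$. Then $\chi_{\bar X}(\cdot/5)=1$ on $X^+$. Since $1-\chi_X\ge0$ has bounded second derivatives, $|\nabla\chi_X|^2\le C(1-\chi_X)$. Integrating the cross term by parts,
$$2\int\chi_X\nabla f\cdot\nabla\zeta\le\int_{X^+}\big((1-\chi_X)|\nabla f|^2+|\nabla^2f|^2+C\zeta^2\big).$$
Consequently
$$\|f+\zeta\|_X^2\le\int_{X^+}\Big(|\nabla f|^2+3\sum_{r=2}^4|\nabla^rf|^2\Big)+C\|\zeta\|^2_{H^4(X^+)}\le\|\varphi\|^2_{\bar X}+C\|\zeta\|^2_{H^4(X^+)}.$$
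The covariance of $\zeta$ in $H^4(X^+)$ has bounded norm and trace at most $C|X|$. The Gaussian integral is therefore at most $2^{|X|}$ for small $\kappa$. ∎

### 4.2 General RG step

For connected $U$ and small $Y$ define
$$K^\sharp(U,\varphi)=\sum_{\bar X=U}\mathbb E\,K(X,\varphi(\cdot/L)+\zeta),\qquad c_Y=\langle K^\sharp(Y,\theta)\rangle_\theta,\qquad e(K)=\sum_{Y\supset B}\frac{c_Y}{|Y|}.$$
Here $\langle\cdot\rangle_\theta$ averages over constant fields, and $B$ is any block. Then set
$$\mathcal RK(U)=\sum K^\sharp(X)\prod_{Y\in\mathcal Y}(e^{-c_Y}-1).$$
This sum is over polymers $X$ and sets $\mathcal Y$ of small polymers whose total union is $U$. The range of $\zeta$ is less than $L$, so the left side of (3.1) equals $Z_{K^\sharp}$. Expanding $Z_{K^\sharp}\prod_Ye^{-c_Y}$ proves (3.1).

We use two geometric facts from [Brydges, 2009, Section 6]. There is $\vartheta>0$ such that a polymer with $r$ components satisfies $(1+\vartheta)|\bar X|\le|X|+8(1+\vartheta)r$. If $X$ is connected and not small, then $(1+\vartheta)|\bar X|\le|X|$.

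The first fact and Lemma 4.1 give, for $\|K\|$ small,
$$|K^\sharp(U)|\le A^{8(1+\vartheta)}\|K\|\,\big((2L)^{L^2}A^{-1-\vartheta}\big)^{|U|}G(U).$$
The sum defining $\mathcal RK(U)$ has at most $C^{|U|}$ terms. Hence, for $A$ large and $\|K\|$ small,
$$|\mathcal RK(U)|\le C(A,L)\,\|K\|\,(2A)^{-|U|}G(U). \tag{4.1}$$
Each value $\mathcal RK(U,\varphi+\psi)$ is holomorphic in $K$, so (4.1) makes $\mathcal R$ holomorphic. The symmetries follow from the formulas.

### 4.3 Dimensional bounds

The derivative $D\mathcal R(0)K$ is the sum in $K^\sharp$ restricted to connected $X$, with the $\theta$-average subtracted when $U$ is small. By the second geometric fact, the polymers that are not small contribute an operator of norm at most $2(2L)^{L^2}A^{-\vartheta}$.

Let $X$ be small and $U=\bar X$. Let $x_0$ be the centre of a block of $X$, chosen covariantly under translations. In this subsection constants do not depend on $L$ or $A$. Decompose $K(X)=\sum_qK_q$ with $K_q(\varphi+\theta)=e^{iq\theta}K_q(\varphi)$, and put $F_q(f)=\mathbb EK_q(f+\zeta)$.

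For $q\ne0$, shift $\zeta$ by $i\,\mathrm{sgn}(q)\,\mathcal C_L(\cdot-x_0)$, as in [Dimock and Hurd, 2000]. This produces the factor $e^{(1/2-|q|)\mathcal C_L(0)}=L^{2-4|q|}$. The nonconstant part of the shift has $C^2(X)$ norm less than $\mathfrak h/2$ if $\mathfrak h$ is large. The derivatives of $\zeta$ have variances bounded uniformly in $L$. Thus, for real $f$ and $\|\psi\|_{C^2(X)}\le\mathfrak h/2$,
$$|F_q(f+\psi)|\le Cd_q\|K\|A^{-|X|}G(X,f)^2,\qquad d_0=1,\quad d_q=L^{2-4|q|}. \tag{4.2}$$

Now let $f=(\varphi+\psi)(\cdot/L)-(\varphi+\psi)(x_0/L)$ and $N_\varphi=1+\|\varphi\|_U$. By Sobolev's inequality, $\|f\|_{C^2(X)}$ and $\|\varphi(\cdot/L)\|_X$ are at most $CN_\varphi/L$. So (4.2) bounds $F_q(\xi f)$ without regulator on the disc $|\xi|\le cL/N_\varphi$. At $\xi=1$ it gives a bound with regulator $G(U,\varphi)^{1/2}$. By Cauchy's estimate, the Taylor remainder of order $r$ at $\xi=1$ is at most
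$$Cd_qL^{-r-1}\|K\|A^{-|X|}G(U,\varphi).$$

Take $r=2$ for $q=0$ and $r=0$ for $|q|=1$. The terms with $|q|\ge2$ sum to $O(L^{-6})$. For $q=0$ the constant is subtracted, and the linear term vanishes by evenness. In the quadratic term we may replace $f$ by its linear approximation. Up to $O(L^{-3})$, the contribution of $X$ is therefore $L^{-2}$ times a combination of $\cos\varphi$ and a quadratic form in $\nabla\varphi$, both evaluated at $x_0/L$.

If $|U|\ge2$, there are only $O(L)$ such $X$. If $U$ is a block, their sum is a Riemann sum. By the symmetry of the square, it is within $O(1/L)$ of a combination of $v_1$ and $v_2$.

Directly from the definition, $D\mathcal R(0)v_i=v_i$. We have shown that the operator induced on $\mathcal B/\mathrm{span}(v_1,v_2)$ has norm at most $\frac12$ for large $L$ and $A$. The Riesz projection at $1$ gives the invariant complement, which we equip with the quotient norm. This proves Theorem 3.1. ∎

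### 4.4 Finite volume

For $K\in\mathcal B$, let $K^M$ be the activity on $\mathbb T_M$ that equals $K$ on polymers contained in a square of side $M/2$, and vanishes otherwise. Put $M_j=M/L^j$.

**Lemma 4.2.** *Let $\tilde K_j$ be the iterates of a torus activity with $\|\tilde K_0-K_0^M\|\le Ce^{-cM}$. Suppose that $K_0,\dots,K_j$ are small, that $M$ is large, and that $M_j$ exceeds a fixed constant. Then*
$$\|\tilde K_j-K_j^{M_j}\|\le C^{j+1}e^{-cM}+2^{-M_j/4}\sum_{i<j}2^{i-j}\|K_i\|. \tag{4.3}$$
*If $Z_{\tilde K_0}>0$, every limit point of $M^{-2}\log\mathbb E_MZ_{\tilde K_0}$ equals $\sum_{i<j}L^{-2i-2}e(K_i)+O(L^{-2j})$.*

*Proof.* The value $\mathcal RK(U)$ involves only polymers inside $LU$. Hence (4.1) gives $\|\mathcal R(K^M)-(\mathcal RK)^{M/L}\|\le C2^{-M/2L}\|K\|$. Since $\mathcal R$ is Lipschitz, (4.3) follows by induction.

For the second claim we need $|\log\mathbb E_{M_j}Z_{\tilde K_j}|\le CM_j^2$. The upper bound follows from $|Z_{\tilde K_j}|\le2^{M_j^2}G(\mathbb T_{M_j})$.

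For the lower bound, note that $Z_{\tilde K_j}>0$ by (3.1). Restrict to the event that the derivatives of $\varphi$ of orders $1$ to $4$ are everywhere bounded by a large constant. Its probability is at least $2^{-M_j^2}$ by the Gaussian correlation inequality [Royen, 2014]. On this event the cluster expansion converges [Kotecký and Preiss, 1986] and gives $|\log Z_{\tilde K_j}|\le CM_j^2$. ∎

## 5. Leading part of the RG map

We identify the low order terms of $\mathcal R$ through two observables. With $p_*=(2\pi/25,0)$, set
$$W(K)=-\frac2{p_*^2}\lim_{M\to\infty}\frac1{M^2}\Big\langle\log\frac{Z_{K^M}(\theta+p_*\cdot x)}{Z_{K^M}(\theta)}\Big\rangle_\theta,\qquad \Pi(K)=\lim_{M\to\infty}\frac{\langle\cos\theta\,\log Z_{K^M}(\theta)\rangle_\theta}{M^2}.$$
By the cluster expansion both are holomorphic near $0$. One has $DW(0)v_1=1$ and $D\Pi(0)v_2=1/a_0$. By (3.1) and (4.3), their values at $K_j$ can be computed from the initial interaction and one Gaussian integral with covariance $\mathcal C_{L^j}$.

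### 5.1 The line of fixed points

At $z=0$ both families describe a weight $e^{-(\varphi,Q\varphi)/2}$ with $\hat Q(p)=bp^2+O(|p|^4)$. For the lattice family $b=\beta^{-1}-(8\pi)^{-1}$, see Appendix A.

**Lemma 5.1.** *There is a holomorphic curve of fixed points $K_*(b)=bv_1+O(b^2)$. For both families, $K_j|_{z=0}\to K_*(b)$ exponentially fast. On $\iota$-odd activities, the dominant eigenvalue of $D\mathcal R(K_*(b))$ is simple and equals*
$$\lambda=L^{2-2g}.$$
*The vectors $\lambda^{-j}\partial_zK_j|_{z=0}$ converge exponentially fast and holomorphically in $b$. At $b=0$ the limit is $v_2$ for the local family, and $\omega v_2$ with $\omega>0$ for the lattice family.*

*Proof.* At $z=0$ the activities are invariant under all constant shifts of the field. On this subspace we may use as coordinates $W$ and the component in the contracting complement. Adding $p\cdot x$ to the field multiplies the initial weight by $e^{-bp^2M^2/2}$, and (3.1) preserves this property. Thus $W(K_j)=b$ for every $j$. At fixed $W$ the other coordinate evolves by a contraction. This proves the first two claims.

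By perturbation theory the odd sector has a simple dominant eigenvalue $\tilde\lambda$ near $1$. The linearizations along the orbit converge exponentially fast, so $\tilde\lambda^{-j}\partial_zK_j$ does too. For the local family its limit is close to $v_2$. On the other hand, for real $b$, the quantity $\partial_z\Pi(K_j)|_{z=0}$ is a positive constant times
$$L^{2j}\exp\Big(-\frac12\int\frac{\hat{\mathcal C}_{L^j}}{1+\hat Q\,\hat{\mathcal C}_{L^j}}\frac{d^2p}{(2\pi)^2}\Big)=L^{(2-2g)j}e^{O(1)}.$$
This gives first $\tilde\lambda=\lambda$, and then $\omega>0$. ∎

For small $b>0$ we have $\lambda>1$, and the local family defines an unstable curve
$$K^u(\hat z)=\lim_{j\to\infty}K_j(b,\lambda^{-j}\hat z),\qquad \mathcal RK^u(\hat z)=K^u(\lambda\hat z). \tag{5.1}$$
To see this, let $d_j=\|K_j(b,z)-K_j(b,0)\|$ in a norm adapted to $D\mathcal R(K_*(b))$. Then $d_{j+1}\le(\lambda+Ce^{-cj}+Cd_j)d_j$, so $d_j\le C\lambda^j|z|$ as long as this is small. The coefficient of $z^r$ obeys a linear recursion with growth rate $\lambda$ and a source of size $\lambda^{rj}$. By induction on $r$, every Taylor coefficient in (5.1) converges exponentially fast. The constants here depend on $b$.

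### 5.2 Second order terms

Take the local family with $b=0$. A Gaussian computation gives
$$[z^2]W(K_j)=\frac{2L^{2j}}{p_*^2a_0^2}\int e^{-\mathcal C_{L^j}(0)}\big(e^{\mathcal C_{L^j}(x)}-1\big)\Big(1-\cos\frac{p_*\cdot x}{L^j}\Big)dx=\pi j\log L+O(1).$$
Here we used that $e^{\mathcal C_\ell(x)-\mathcal C_\ell(0)}=a_0^2|x|^{-4}(1+O(|x|^2/\ell^2))$ for $1\le|x|\le\ell$.

The contracting part of $[z^2]K_j$ is bounded in $j$. Hence one step increases the $v_1$ component by $\pi z^2\log L$. By Lemma 5.1, one step multiplies the $v_2$ component by $1+16\pi b\log L$, to first order. The involution and the fixed curve exclude other quadratic terms. In the variables of Theorem 3.3, the quadratic map is $(s,y)\mapsto(s-y^2,\,y-sy)$.

### 5.3 Proof of Theorem 3.3

First straighten the fixed curve, so that it becomes $\{y=0,K^\perp=0\}$. Since $1$ is not in the spectrum on the contracting complement, there is a unique formal invariant graph over the $(s,y)$ plane. It is $\iota$-equivariant and contains the fixed curve.

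The map induced on this graph is tangent to the identity. It is therefore the time one map of a unique formal vector field. This field is equivariant and vanishes at $y=0$, so
$$\dot s=-y^2F_1(s,y^2),\qquad \dot y=-yF_2(s,y^2),\qquad F_1(0)=1,\quad F_2=s+O(s^2,y^2).$$
In the variables $(s,y^2)$ the field is $y^2$ times a nonvanishing field. It thus has a first integral $s^2-y^2+\cdots$.

We now reduce it as in [Kostov, 1984]. By Weierstrass preparation we can translate $s$ and choose the first integral $t$ so that $s^2-t$ is $y^2$ times a unit with constant term $1$. By Weierstrass division, the differential of time along orbits is
$$-\Big(\frac{A_1(t)+A_2(t)s}{s^2-t}+H(s,t)\Big)ds,\qquad A_1(0)=1.$$
The term $H$ is removed by flowing along the field with $H=0$ for the time $-\int_0^sH$. The coefficient $A_1$ is made equal to $1$ by rescaling $s$ and $t$. Finally we multiply $y$ by a unit so that $y^2=s^2-t$. The result is (3.4).

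All these changes are real, equivariant and tangent to the identity. Truncate them at order $m$. The errors vanish on the fixed curve, so they are $O(|y||x|^m)$. This gives (3.3). ∎

## 6. Multipole coefficients

### 6.1 Proof of Theorem 3.4

Let $N=2n$. We allow arbitrary exponents $a_{ij}$, $i<j$. For $J\subset\{1,\dots,N\}$ with $|J|\ge2$, put $\delta_J=\sum_{i<j\in J}a_{ij}+|J|-1$. Write $\delta$ for $\delta_J$ when $J$ is the whole set.

Consider the integral of $\prod|x_i-x_j|^{d\,a_{ij}}$ against a test function, in dimension $d=1$ or $2$. Blow up the diagonals in order of increasing dimension. Each distance becomes a positive smooth function times a monomial in the boundary defining functions. So the integral is meromorphic in $a$, with simple poles on the hyperplanes $d\,\delta_J\in\{0,-1,\dots\}$. For $d=1$ this holds for each ordering of the points.

At $a_{ij}=2g_n\sigma_i\sigma_j$, with $\sigma_J=\sum_{i\in J}\sigma_i$, we have
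$$2\delta_J=(2-\tfrac1n)\sigma_J^2+\tfrac{|J|}n-2 .$$
This is positive if $\sigma_J\ne0$. For a proper neutral $J$ it is not an integer, because $n$ is odd. Thus the only pole through this point is $\delta=0$, and only the term with $2n$ particles in (3.5) contributes to $r_n$. Since $\alpha=2\delta$,
$$r_n=\frac{2\pi}{n!^2}\,\mathcal J,\qquad \mathcal J=\int\prod_{i<j}|x_i-x_j|^{2a_{ij}}\,dx_3\cdots dx_N\quad(|x_1-x_2|=1). \tag{6.1}$$
Here $\mathcal J$ is continued within $\{\delta=0\}$ from a neighbourhood of $a_{ij}=-2/N$. There $\delta_J>0$ for all proper $J$, so the integral converges. Being a residue, it does not depend on which pair of points is fixed.

In the same way, for an ordering $o$ of $N$ points on the line, let $I_o$ be the integral of $\prod|u_i-u_j|^{a_{ij}}$ over that ordering, with any two points fixed at distance one.

*1. Factorization.* Let $\mathsf M_{oo'}=\exp(i\pi\sum a_{ij})$, summed over the pairs on which $o$ and $o'$ disagree. We claim that on $\{\delta=0\}$
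$$\mathsf MI=0,\qquad \langle I,(\partial_{a_{ij}}\mathsf M)I\rangle=-2\pi i\,(2/i)^{N-2}\mathcal J, \tag{6.2}$$
where the pairing is bilinear. These are forms of the relations of Plahte [1970] and of Kawai, Lewellen and Tye [1986].

For the first, take the product of $(u_j-u_i+i0)^{a_{ij}}$ over the pairs with $i$ before $j$ in $o$. It is the boundary value of a holomorphic function of polynomial growth in a tube. As a distribution it is therefore entire in $a$. Its residue at $\delta=0$ is $\sum_{o'}\mathsf M_{oo'}I_{o'}$, which must vanish.

For the second, take $a$ real and near $-2/N$. Put $x_1=0$, $x_2=(0,\varrho)$ and $x_l=(\xi_l,\varrho\,\xi_l')$. By homogeneity,
$$\varrho^{-2}\mathcal J=\varrho^{N-2}\int\prod_{i<j}\big((\xi_i-\xi_j)^2+\varrho^2(\xi'_i-\xi'_j)^2\big)^{a_{ij}}.$$
Both sides are holomorphic for $\operatorname{Re}\varrho>0$. Let $\varrho\to i$ along the unit circle, and put $u=\xi+\xi'$, $u'=\xi-\xi'$. The integrand is dominated by $\prod|(u_i-u_j)(u'_i-u'_j)|^{a_{ij}}$, which is integrable. It acquires the phase $\mathsf M_{oo'}$, where $o,o'$ are the orderings of $u,u'$.

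Since $u_2=1$ and $u_2'=-1$, we get $-\mathcal J=\frac12(i/2)^{N-2}\sum I_o\mathsf M_{oo'}I_{o'}$, summed over the $o,o'$ that disagree on $\{1,2\}$. This proves (6.2) by analytic continuation.

Now set $a_{ij}=2g\sigma_i\sigma_j$. At $g_n$, the number $I_o$ depends only on the word $\mathsf w$ formed by the ordered charges. Let $\mathsf B_{\mathsf{ww}'}(g)$ be the sum of $\mathsf M_{oo'}$ over the $o'$ with word $\mathsf w'$, for any $o$ with word $\mathsf w$. Regard $I$ as a vector indexed by words. Since $\sum_{i<j}\sigma_i\sigma_j=-n$, equations (6.1) and (6.2) give, at $g=g_n$,
$$\mathsf BI=0,\qquad |\langle I,\mathsf B'I\rangle|=2n\,4^{n-1}|r_n|. \tag{6.3}$$

*2. The quantum group.* Put $q=e^{i\pi(g-1)}$. The symmetric matrix $\mathsf B$ is the standard form on the free algebra with generators $e_\pm$, for the Cartan matrix of $\widehat{\mathfrak{sl}}_2$, in degree $(n,n)$. We use two known facts. Conventions differ by $q\to q^{-1}$, reversal of words, signs and powers of $q$, none of which affects the absolute values below.

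(i) Over $\mathbb Q(q)$, the kernel of the form is the ideal generated by the quantum Serre relations [Lusztig, 1993, Chapter 33].

(ii) On the quotient, the inverse form is $(q-q^{-1})^{-2n}$ times the degree $(n,n)$ part of
$$R_{\prec}\ \exp\Big((q-q^{-1})^2\sum_{r\ge1}\frac{r}{q^{2r}-q^{-2r}}\,E_r\otimes F_r\Big)\ R_{\succ}.$$
See [Tolstoy and Khoroshkin, 1992] and [Boos et al., 2010, Section 2.1]. The factors $R_\prec,R_\succ$ are products of $q$-exponentials of real root vectors. These vectors are obtained from $e_\pm$ by repeated commutators with $E_1'=e_+e_--q^{-2}e_-e_+$, each divided by $q+q^{-1}$. For $r\ge2$, the vector $E_r'$ is a $q$-commutator of $e_-$ with a non-simple real root vector. Finally
$$(q-q^{-1})\sum_rE_rx^r=\log\Big(1+(q-q^{-1})\sum_rE'_rx^r\Big),$$
and $F_r$ is obtained from $E_r$ by reversing words and inverting $q$.

Let $\Theta$ be the lift of the inverse form given by these formulas, so that $\mathsf B\Theta\mathsf B=\mathsf B$. Let $\mathbf 1$ be the character $e_\pm\mapsto1$. It annihilates the Serre relations, so $\mathsf B\Theta\mathbf 1=\mathsf B\Theta^{T}\mathbf 1=\mathbf 1$ by (i). It also annihilates commutators, so $|\mathbf 1(E_n)|=|\mathbf 1(F_n)|=|q-q^{-1}|^{2n-1}/n$.

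At $g_n$ we have $q=e^{-i\pi/2n}$, and the only denominator of $\Theta$ that vanishes is $q^{2n}-q^{-2n}$. Hence $\Theta$ has a simple pole with a residue $h_1\otimes h_2$ of rank one, and
$$|\mathbf 1(h_1)\mathbf 1(h_2)|=\frac{(2\sin\pi g_n)^{2n}}{4\pi n^2}.$$
Evaluate the three identities for $\Theta$ on $I$, use $\mathsf B(g_n)I=0$, and let $g\to g_n$. We obtain
$$\langle I,\mathsf B'I\rangle=\langle h_1,\mathsf B'I\rangle\langle h_2,\mathsf B'I\rangle,\qquad \mathbf 1(I)=\mathbf 1(h_1)\langle h_2,\mathsf B'I\rangle=\mathbf 1(h_2)\langle h_1,\mathsf B'I\rangle .$$
Together with (6.3), this gives
$$|r_n|=8\pi n\,(4\sin\pi g_n)^{-2n}\,|\mathbf 1(I)|^2. \tag{6.4}$$

*3. The gas on a circle.* It remains to compute $\mathbf 1(I)=\sum_{\mathsf w}I_{\mathsf w}$. For $0<g<\frac12$,
$$\frac1{n!^2}\int\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^{2g\sigma_i\sigma_j}\frac{d^N\theta}{(2\pi)^N}=\sum_{l_1\ge\dots\ge l_n\ge0}\ \prod_{i=1}^nf(l_i+g(n-i)), \tag{6.5}$$
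where $f(k)=\big(\Gamma(k+g)/\Gamma(g)\Gamma(k+1)\big)^2$. This is the formula of Fendley, Lesage and Saleur [1995]. It follows from the Cauchy identity and the torus norms of Jack polynomials [Macdonald, 1995, VI.10]. The polar part of the left side at $g_n$ is $(2\pi)^{1-2n}\mathbf 1(I)/\delta$.

Let $\mathcal Z(k)$ be the generating series in $x$ of the right sides of (6.5), with all arguments of $f$ shifted by $k$. Separating the case $l_n=0$ gives $\mathcal Z(k)=\mathcal Z(k+1)+xf(k)\mathcal Z(k+g)$. Put $D(k)=\log\frac{\mathcal Z(k)}{\mathcal Z(k+1)}$ and $\tilde D(k)=\log\frac{\mathcal Z(k)}{\mathcal Z(k+g)}$. Then
$$1-e^{-D}=xfe^{-\tilde D},\qquad \tilde D(k)=\sum_{l\ge0}\big(D(k+l)-D(k+l+g)\big),\qquad \log\mathcal Z(0)=\sum_{l\ge0}D(l).$$

The first two equations determine the coefficients $D_r,\tilde D_r$ of $x^r$ recursively. The recursion converges, and is holomorphic, for $g$ in a neighbourhood of $(0,1)$. Indeed, by induction and Cauchy's estimate in sectors about the positive $k$ axis,
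$$D_r=p_rf^r\,(1+O(1/k)),\qquad \tilde D_r=g\,p_rf^r\,(1+O(1/k)),$$
with errors understood as $O(f^r/k)$. The series $p(X)=\sum p_rX^r$ solves $1-e^{-p}=Xe^{-gp}$. Lagrange inversion gives $p_r=\frac1r\binom{r(1-g)-1}{r-1}$.

Since $f(k)^n\sim\Gamma(g)^{-2n}k^{-1-\delta}$, the polar part of the right side of (6.5) is $p_n\Gamma(g_n)^{-2n}/\delta$. Therefore
$$\mathbf 1(I)=\frac{(2\pi)^{2n-1}}{n\,\Gamma(g_n)^{2n}}\binom{-1/2}{n-1}.$$
Insert this in (6.4) and use $\Gamma(g)\Gamma(1-g)=\pi/\sin\pi g$. ∎

### 6.2 Residues and the unstable curve

For large odd $n$, choose $b$ so that $g=g_n$. Then $\lambda^{2n}=L^2$. Put $\mu_n=[\hat z^{2n}]\,e(K^u(\hat z))$.

**Lemma 6.1.** *As $n\to\infty$ through odd integers, $|\mu_n|=(C+o(1))\,n^{-2}(2\pi n)^{2n}$ with $C>0$.*

*Proof.* Rescale the local family on $\mathbb T_M$ to the unit torus, and put $\epsilon=1/M$. We obtain the gas (3.5), with the Fourier transform of $G_{\mathbb T}$ multiplied by
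$$\frac{v(\epsilon p)}{g+(1-g)v(\epsilon p)}.$$
Its activity is $z\,a(g)\epsilon^{2g-2}(1+O(\epsilon^2))$, where $a$ is holomorphic near $(0,1]$. The choice of $a_0$ gives $a(1)=1$. Let $F(\epsilon,g)$ be the analogue of $a_n(g)$ for this gas.

Iterate (3.1) until the torus has a fixed size $M_j$. By (5.1) and (4.3), for real $g$ near $g_n$,
$$F(\epsilon,g)=\frac{\epsilon^\alpha}{L^2a(g)^{2n}}\sum_{i<j}L^{\alpha i}\big(\mu(g)+O(e^{-ci})\big)+O(1),\qquad \mu(g_n)=\mu_n. \tag{6.6}$$

We compare this with the expansion of $F$ as $\epsilon\to0$. The function $F$ is a combination of integrals over $2n$ points, split into groups that do not interact. For each partition $\mathcal P$ refining the groups, blow up the set where $\epsilon=0$ and the points of each part coincide. Every pair weight becomes a positive smooth function times a monomial in the boundary defining functions.

Hence $F$ has an expansion in powers of $\epsilon$ and $\log\epsilon$, see [Melrose, 1992]. Its Mellin transform $\mathcal M(\varsigma,g)=\int_0^1\epsilon^{\varsigma-1}F\,d\epsilon$ is meromorphic. Each $\mathcal P$ contributes simple poles on the lines
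$$\varsigma+4n(1-g)+2g\sum_{J\in\mathcal P}\sigma_J^2-2|\mathcal P|\in\{0,-1,\dots\}.$$

Suppose that such a line contains $(0,g_n)$. Then $n$ divides the even number $\sum\sigma_J^2$, so $2n$ divides it. If this sum is $0$, the line is $\varsigma+\alpha=0$. If it is $2n$, then $\mathcal P$ consists of singletons and the line is $\varsigma=0$. Larger values are impossible. Thus, near $(0,g_n)$,
$$\mathcal M=\frac{H(\varsigma,g)}{\varsigma\,(\varsigma+\alpha)^d}$$
with $H$ holomorphic.

For small $\alpha<0$, (6.6) gives $F=O(\epsilon^\alpha)$ along a sequence $\epsilon\to0$. The pole at $\varsigma=-\alpha$ is then simple, so we may take $d=1$. For $g<\frac12$ we have $F\to a_n(g)$. By continuation, the residue at $\varsigma=0$ is $a_n(g)=H(0,g)/\alpha$.

Therefore $H(0,g_n)=r_n$, and $r_n$ is the coefficient of $\log(1/\epsilon)$ in $F(\epsilon,g_n)$. Comparing with (6.6) gives $\mu_n=L^2(\log L)\,a(g_n)^{2n}r_n$. The factor $a(g_n)^{2n}$ has a nonzero limit, and Theorem 3.4 concludes the proof. ∎

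## 7. Complex flow of the couplings

From now on $h$ is a large integer. We write $\varpi$ for any quantity that is $O(h^{C-m})$ with an exponent $C$ independent of $m$. Since $\eta(0)$ does not depend on $m$, we can fix $m$ so large that all such terms are negligible below.

### 7.1 Time coordinates

The flow (3.4) has the same orbits as (1.1). At $x^+(t,\sigma)$ its time coordinate is
$$\ell=\sigma-\eta(t)\log y .$$
The points that approach a blow up are parametrized by
$$x^-(t,w)=\Big(-\sqrt t\coth(\sqrt t\,u),\ \frac{\sqrt t}{\sinh(\sqrt t\,u)}\Big),\qquad w=u+\eta(t)\log y .$$
We use this chart for $|t||u|^2\le2$, $|u|$ large and $|\arg u|\le5\pi/6$. There $u\mapsto w$ is invertible. The map $\Phi$ preserves $t$, increases $\ell$ by one and decreases $w$ by one. Near the pole $\sigma=\pi/\sqrt{-t}$, the two charts are related by
$$\ell+w=\sigma+u=\pi/\sqrt{-t}. \tag{7.1}$$

For $|t||\sigma|^2\le2$ we have $|x|\asymp|\sigma|^{-1}$. By scaling, a displacement of $x$ of size $|x|^{r+1}$ has the effect
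$$\delta t=O(|\sigma|^{-r-2}),\qquad \delta\ell=O(|\sigma|^{1-r}). \tag{7.2}$$
The same holds in the chart $(t,w)$.

### 7.2 Passing near the pole

Let $\Omega=\{w:|\arg(w-w_0)|\le2\pi/3\}$, where $w_0$ is a large constant.

**Lemma 7.1.** *Fix $C_2$. For $c$ small and $h$ large, suppose that*
$$\operatorname{dist}(w,\Omega)\le2,\qquad \operatorname{Re}w\ge-h/2,\qquad |w|\le C_2h,\qquad |t|\le ch^{-2}.$$
*If $x=x^-(t,w+h)$ and $\|K^\perp\|\le|x|^3$, then the first $h$ iterates of $(x,K^\perp)$ are defined and small. The same is true if $\|K^\perp\|\le|x|^3$ and $|x|\le c_1/h$, with $c_1$ a small constant.*

*Proof.* By (3.3), the condition $\|K^\perp\|\le|x|^3$ is preserved. The second claim follows from $|x'|\le|x|+C|x|^2$.

For the first, (7.2) shows that the $i$-th step changes $t$ by $O(|w_i|^{-5})$ and $w$ by $-1+O(|w_i|^{-2})$. The shape of $\Omega$ gives $|w+r|\ge c(w_0+|w|+r)$ for $r\ge0$. By induction, $|w_i-(w+h-i)|\le C/w_0$ and $|t_i-t|\le C|w_i|^{-4}$. So the orbit stays in the chart, and $|x_i|\le C/w_0$. ∎

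Thus $e\circ\mathcal R^h$ is holomorphic and bounded on these sets. By Cauchy's estimate, it changes by $\varpi$ when a starting point in $\mathcal K$, away from the boundary, moves by $\varpi$.

Let $\mathcal H$ be the part of $\partial\Omega$ with $\operatorname{Re}w\ge-h/4$, oriented upwards. Define
$$\mathcal E(t,w)=e\big(\mathcal R^h(x^-(t,w+h),0)\big),\qquad S_h(t)=\frac1{2\pi i}\int_{\mathcal H}\mathcal E(t,w)\,L^{2w}\,dw. \tag{7.3}$$
The function $S_h$ is holomorphic for $|t|\le ch^{-2}$, real on the real axis, and bounded uniformly in $h$.

### 7.3 The function $S_h$ does not vanish

**Lemma 7.2.** *The number $\gamma=1+2\eta(0)\log L$ is a nonnegative even integer. There is $C_S\ne0$ such that $h^{2\gamma}S_h(\xi h^{-4})\to C_S\,\xi^{\gamma/2}$, locally uniformly in $\xi\in\mathbb C$.*

*Proof.* Take an odd $n\in[h^2,2h^2]$ and the curve $K^u$ at $g=g_n$. Let $t_n$ be the value of $t$ at the fixed point $K^u(0)$. Then $\sqrt{t_n}=n^{-1}\log L\,(1+O(1/n))$.

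*1. Continuation of the curve.* For small $\hat z\neq0$ the ratio $\|K^\perp\|/|y|$ is less than $1$ on the curve. Iterating (3.3) forwards from $\lambda^{-i}\hat z$, with $i\to\infty$, shows that the curve lies in $\mathcal K$.

Put $\nu=\sqrt t$, $\eta=\eta(t)$ and
$$\rho=\frac y{\nu-s},\qquad Y=y\,(\nu-s)^{-1/(1-\nu\eta)}.$$
Then $\nu-s=2\nu/(1-\rho^2)$. The map $\Phi$ multiplies $Y$ by $e^{\nu/(1-\nu\eta)}$. In the outgoing chart, $\rho=e^{-\nu u}$ and $Y=e^{-\nu w/(1-\nu\eta)}$.

Consider a disc in $\hat z$ on which $K^u$ is defined, $|\rho|<1$ and $|x|\le h^{-1}\log h$. Suppose that a holomorphic function on this disc satisfies $f(\hat z)-f(\hat z/\lambda)=\varpi$. Schwarz's lemma and a geometric sum then give $f-f(0)=\varpi$. By (3.3) this applies to $t$, so $t=t_n+\varpi$.

For $f=\log(Y/\hat z)$ the difference equals $\nu/(1-\nu\eta)-\log\lambda+\varpi$. It vanishes at $0$, so it is $\varpi$ throughout. Hence
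$$\frac\nu{1-\nu\eta}=\log\lambda+\varpi,\qquad Y=Y_1\hat z\,(1+\varpi),$$
where $Y_1$ is the derivative at $0$. Also $\rho=Y(1+O(n^{-1}\log n))$. If $|Y_1\hat z|\le\lambda^{-3h/4}$, it follows that $|\rho|\le1-ch/n$, and so $|x|\le C/h$. By continuity in the radius and (5.1), the curve extends to this whole disc with these estimates.

*2. The contour integral.* Write $(Y_1\hat z)^2=\lambda^{-2w}$, with $\operatorname{Re}w\ge-h/4$ and $|\operatorname{Im}w|\le\pi/(2\log\lambda)$. Consider the point $K^u(\lambda^{-h}\hat z)$. If $|w|\ge C_2h$ with $C_2$ large, it has $|x|\le c_1/h$. Otherwise, up to $\iota$, it is within $\varpi$ of $(x^-(t_n,w+h),0)$.

By Lemma 7.1, the even function $e(K^u(\hat z))$ continues holomorphically and boundedly to the part of this region where $w\in\Omega$. Apply Cauchy's formula in $\hat z^2$ on the boundary, noting that $(Y_1\hat z)^{-2n}=L^{2w}$. The line $\operatorname{Re}w=-h/4$ contributes $O(L^{-h/2})$, so
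$$\mu_n=2\log\lambda\;Y_1^{2n}\,\big(S_h(t_n)+\varpi\big). \tag{7.4}$$

*3. Conclusion.* By Lemma 5.1 and Theorem 3.3, $dy/d\hat z=4\pi\log L\,(1+O(1/n))$ at $0$. This error, and the one in $\sqrt{t_n}$, are holomorphic functions of $1/n$. Since $Y_1=(2\nu)^{-1/(1-\nu\eta)}\,dy/d\hat z$, we get
$$Y_1^{2n}=(C+o(1))\,(2\pi n)^{2n}\,n^{2\eta(0)\log L},\qquad C>0.$$
Now (7.4) and Lemma 6.1 give $|S_h(t_n)|=(C+o(1))\,n^{-\gamma}$ with $C>0$.

The function $S_h$ is bounded on $|t|\le ch^{-2}$. Therefore $h^{2\gamma}S_h(\xi h^{-4})$ differs by $o(1)$, locally uniformly, from a real polynomial of degree at most $|\gamma|$. The points $h^4t_n$ become dense in an interval of the positive axis, and at these points its modulus tends to $C'\xi^{\gamma/2}$ with $C'>0$.

So the polynomials are bounded, and each limit point equals $\pm C'\xi^{\gamma/2}$. This forces $\gamma/2$ to be a nonnegative integer. By (7.4) the sign is that of $\mu_n$. The ranges of $n$ for consecutive $h$ overlap, so the sign is eventually constant. ∎

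## 8. Exact asymptotic formulas

### 8.1 The critical trajectory

We begin the proof of Theorem 3.5. Put $\Sigma_j=\Sigma+j$ and $K_j=\mathcal R^jK(\beta)$. Write $x_j=x^+(t_j,\sigma_j)$ and $\ell_j=\ell(x_j)-j$.

We claim that there are nested domains $\mathcal D_j$ on which $|\sigma_j-\Sigma_j|\le\Sigma_j/2$ and which $t_j$ maps biholomorphically onto $\{|t|<(2\Sigma_j)^{-2}\}$. On $\mathcal D_j$, (3.3) and (7.2) give
$$t_{j+1}-t_j=O(\Sigma_j^{-m-2}),\qquad \ell_{j+1}-\ell_j=O(\Sigma_j^{1-m}),\qquad \sigma_{j+1}-\sigma_j=1+O(\Sigma_j^{-1}). \tag{8.1}$$
Consecutive radii differ by an amount of order $\Sigma_j^{-3}$. On the disc of intermediate radius, Cauchy's estimate gives $dt_{j+1}/dt_j=1+O(\Sigma_j^{1-m})$. Rouché's theorem then proves the claim for $j+1$.

The product of these derivatives converges, and it tends to $1$ as $\Sigma\to\infty$. So the domains shrink to one point $\beta_*$, which is real by symmetry. At this point $K_j\to0$ and $t_j=O(\Sigma_j^{-m-1})$. Each $\mathcal D_j$ contains a disc of radius $c\Sigma_j^{-2}$ about $\beta_*$.

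Set $\tau=\beta-\beta_*$, $\mathfrak a=\lim t_j'(\beta_*)$ and $\ell_*=\lim\ell_j(\beta_*)$. Summing the Cauchy estimates for (8.1), we find for $|\tau|\le ch^{-2}$
$$t_h=\mathfrak a\tau+O(|\tau|^2)+\varpi,\qquad \ell_h=\ell_*+O(|\tau|)+\varpi. \tag{8.2}$$

### 8.2 Large order coefficients

Let $k$ be large. Set
$$h=\lfloor\sqrt k\rfloor,\qquad \Psi_*=\sup_{T>0}L^{-2T}(\mathfrak aT^2/\pi^2)^k .$$
The $j$-th term of (3.6) is at most $CL^{-2j}(C\Sigma_j)^{2k}$. For a large $C_3$, the terms with $j\notin[k/C_3,C_3k]$ thus sum to $O(e^{-k}\Psi_*)$. Fix $j$ in this interval, and let
$$|\tau|\le\pi^2\mathfrak a^{-1}(j-h/4)^{-2}. \tag{8.3}$$

Follow the orbit of $\Phi$ that starts from $x_h$, at times $h\le i\le j-h$. It has $\sigma=i+O(\log k)$, and hence $|\sqrt t\,\sigma|\le\pi(1-c/h)$. Along it, $|x|\le C/h$ and $|y|\ge c/k$. The chart $(t,\ell)$ and its inverse therefore have derivatives bounded by a fixed power of $h$.

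In this chart $\Phi$ is a translation, so the errors in (3.3) simply add. At time $j-h$ the true orbit has
$$t=t_h+\varpi,\qquad \ell=j-h+\ell_h+\varpi .$$

There are two possibilities at that time. Either $|x|\le c_1/h$, or $\sigma$ is within $O(h)$ of the pole $\pi/\sqrt{-t}$. In the second case (7.1) shows that $K_{j-h}$ is within $\varpi$ of $(x^-(t_h,w+h),0)$, where
$$w=T(\tau)-j,\qquad T(\tau)=\frac\pi{\sqrt{-t_h(\tau)}}-\ell_h(\tau).$$
Here $\operatorname{Re}w\ge-h/4-O(1)$, by (8.3) and because $h^2=O(k)$.

Remove from the disc (8.3) the small wedge where $|w|\le h$ and $w\notin\Omega$. By Lemma 7.1, $e(K_j)$ is holomorphic and bounded on what remains.

Let $\tau(T)$ be the inverse of $T(\tau)$. Put $t(T)=t_h(\tau(T))$ and $\Psi(T)=-L^{-2T}\tau(T)^{-k-1}\tau'(T)$. For $\operatorname{Re}T\asymp k$ and $|\operatorname{Im}T|\le h$, (8.2) gives
$$t(T)=-\frac{\pi^2}{T^2}(1+o(1)),\qquad \Psi(T)=2\Big(\frac{-\mathfrak a}{\pi^2}\Big)^k(T+\ell_*)^{2k-1}L^{-2T}(1+o(1)). \tag{8.4}$$
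In particular $|\Psi|\le C\Psi_*$ there.

Apply Cauchy's formula on the boundary of the indented disc. The circular part contributes $O(L^{-h/2}\Psi_*)$. The indentation gives
$$L^{-2j}[\tau^k]e(K_j)=\frac1{2\pi i}\int_{\mathcal H}L^{2w}\,\mathcal E(t(j+w),w)\,\Psi(j+w)\,dw+\varpi\Psi_* .$$

Now sum over $j$ at fixed $w$. The function $\mathcal E(t(T),w)\Psi(T)$ is holomorphic and $O(\Psi_*)$ in the strip. Near the two ends of the range it is $O(e^{-k}\Psi_*)$. On $\mathcal H$ we have $|\operatorname{Im}w|\le h/2$. Integration against $\pi\cot\pi(T-w)$ therefore replaces the sum by the integral over real $T$, with error $O(ke^{-\pi h}\Psi_*)$.

By (7.3), the left side of (3.6) equals
$$\int_{k/C_3}^{C_3k}S_h(t(T))\,\Psi(T)\,dT+\varpi\Psi_* .$$
In this integral $t(T)$ is negative and of order $h^{-4}$. Lemma 7.2 gives $S_h(t(T))=(C_S+o(1))(-\pi^2/T^2)^{\gamma/2}$. By (8.4), the integral is asymptotic to a nonzero constant times
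$$(-\mathfrak a/\pi^2)^k\,(2\log L)^{-2k}\,\Gamma(2k-\gamma).$$
This has size $k^{-\gamma-1/2}\Psi_*$, so it dominates the error. Theorem 3.5 is proved. ∎

### 8.3 Proof of Theorem 2.1

Consider the lattice family. By Lemma 5.1, $K_j(8\pi,0)\to0$ exponentially fast. Hence $d_j=\|K_j(\beta,z)-K_j(8\pi,0)\|$ satisfies $d_{j+1}\le(1+Ce^{-cj}+Cd_j)d_j$. It follows that $K_j$ is holomorphic for $|\beta-8\pi|+|z|\le c/j$, with $d_j\le C(|\beta-8\pi|+|z|)$.

Fix a small $z>0$ and put $j_0=\lceil z^{-1/2}\rceil$. Let $|\beta-8\pi|\le Cz$ and $j_0/2\le j\le j_0$. Cauchy's estimate, Lemma 5.1 and Theorem 3.3 give
$$s_j=\frac{\log L}{4\pi}(\beta-8\pi)+O(z^{3/2}),\qquad y_j=4\pi\omega z\log L+O(z^{3/2}).$$
The contraction in (3.3) during these steps brings $K_{j_0}$ into $\mathcal K$.

Thus $K_{j_0}(\cdot,z)$ satisfies the hypothesis of Theorem 3.5, with $\Sigma^{-1}=4\pi\omega z\log L$. As $z\to0$,
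$$\beta_*-8\pi=16\pi^2\omega z\,(1+o(1)),\qquad \mathfrak a=\frac{(\log L)^2}{8\pi^2}(\beta_*-8\pi)(1+o(1)).$$
Appendix B shows that $\beta_*=\beta_c(z)$ and proves the rest of part a.

For real $\tau$, apply (3.2) with $j$ a small multiple of $|\tau|^{-1/2}$. The error $L^{-2j}$ is smaller than every power of $\tau$. The Taylor remainder of order $r$ of $e(K_i)$ is $O((\Sigma+i)^{2r}|\tau|^r)$, which is summable against $L^{-2i}$. This proves part b, with
$$P_k=[\tau^k]P^0+\varepsilon^2\sum_{i\ge0}L^{-2i-2}[\tau^k]e(K_i).$$
The function $P^0$ and the terms with $i<j_0$ contribute $O(C^k)$. Part c now follows from (3.6), with $\mathfrak b=2\pi\log L/\sqrt{\mathfrak a}$. ∎

## Appendix A. Functional integral formulation

We prove Theorem 3.2. By the sine-Gordon transformation, $Z_\Lambda$ is the expectation of $\exp(2z\sum_x\cos\phi_x)$. Here $\phi$ is a uniform constant plus a Gaussian field. On the lattice rescaled to spacing $\varepsilon$, its covariance is $\beta/\hat\Delta(p)$, where $\hat\Delta(p)=4\varepsilon^{-2}\sum_i\sin^2(\varepsilon p_i/2)$. The torus has side $M=\varepsilon5^N$.

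### A.1 Decomposition of the lattice field

We write $\phi$ as a continuum field plus a short range field. Fix a large $\rho$ and a small $c$, and work in the tube $\{|\operatorname{Im}p|<2\rho\}\subset\mathbb C^2$. Its subset $\{|p^2|\le3c\}$ is bounded, and $v\ne0$ on it. On this subset define
$$Q_1=\frac{\hat\Delta}\beta-\frac{p^2}{8\pi v}+\hat\Delta^2\,\frac{1-v}{8\pi p^2v}.$$
This function is holomorphic, and it tends to $0$ as $\varepsilon\to0$ and $\beta\to8\pi$.

Let $\chi$ be smooth, equal to $1$ for $|p^2|\le2c$ and to $0$ for $|p^2|\ge3c$. By [Hörmander, 1990, Theorem 4.4.2], the equation $\bar\partial f=\hat\Delta^{-2}Q_1\bar\partial\chi$ has a solution in the tube with
$$\int|fe^{p^2}|^2(1+|p|^2)^{-2}\le\int|\hat\Delta^{-2}Q_1\,\bar\partial\chi\,e^{p^2}|^2 .$$
Then $\hat Q=\chi Q_1-\hat\Delta^2f$ is holomorphic. For $|\operatorname{Im}p|\le\rho$ it satisfies $|\hat Q|\le o(1)\,e^{-|\operatorname{Re}p|^2/2}$. We choose $f$ affine in $1/\beta$, and average so that $\hat Q$ is symmetric and real for real $\beta,p$. Note that $\hat Q=bp^2+O(|p|^4)$ with $b=\beta^{-1}-(8\pi)^{-1}$.

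Weight $\mathbb E_M$ by $e^{-(\varphi,Q\varphi)/2}$. The covariance of $\varphi$ becomes $\hat{\mathcal C}'=8\pi v/(p^2+8\pi v\hat Q)$. Set
$$\hat D(p)=\frac\beta{\hat\Delta(p)}-\sum_{l\in\mathbb Z^2}\hat{\mathcal C}'(p+2\pi l/\varepsilon).$$
For $|p^2|<c$ we have $1/\hat{\mathcal C}'=\hat\Delta/\beta+O(\hat\Delta^2)$, so the poles cancel. There are no other poles in the Brillouin zone. Thus $\hat D$ is periodic and holomorphic for $|\operatorname{Im}p|\le\rho$.

On bounded real sets, $\hat D\to8\pi(1-v)/p^2>0$. For large real $p$ the first term dominates. Hence $\operatorname{Re}\hat D>0$. For real $\beta$ it follows that $\phi=\varphi|_{\text{lattice}}+\xi$ in law, with $\xi$ independent of covariance $D$. Therefore
$$Z_\Lambda=\frac{\mathbb E_M\big[e^{-(\varphi,Q\varphi)/2}\;\mathbb E_\xi\,e^{2z\sum_x\cos(\varphi(x)+\xi_x)}\big]}{\mathbb E_M\big[e^{-(\varphi,Q\varphi)/2}\big]}. \tag{A.1}$$
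The denominator is a Gaussian determinant, and it contributes the holomorphic function $P^0(\beta)$.

### A.2 The initial activity

We write the integrand in the numerator of (A.1) as $\exp\sum_XU(X,\varphi)$, with $X$ connected.

For the first factor use $(\varphi,Q\varphi)=-\frac12\iint Q(x-y)(\varphi(x)-\varphi(y))^2$. Assign each pair to the union of the blocks that meet the segment $[x,y]$.

For the second use the Mayer series. By [Brydges and Kennedy, 1987], its coefficients are sums over trees of $\prod_{ij}(-\sigma_i\sigma_jD(x_i-x_j))$, multiplied by averages of Boltzmann factors. These have modulus at most one because $\operatorname{Re}\hat D\ge0$. Assign each tree to the blocks that meet it.

Both $Q$ and $D$ decay like $e^{-\rho|x|/2}$. Hence
$$|U(X,\varphi+\psi)|\le u_X(1+\|\varphi\|_X^2),\qquad u_X=\delta\,e^{-c\rho|X|}.$$
Here $\delta$ is as small as we wish when $\varepsilon$ and $|\beta-8\pi|$, and then $|z|$, are small.

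Let $K_0(Y)=\sum\prod_X(e^{U(X)}-1)$, summed over the sets of connected polymers with union $Y$. We have
$$|e^{U(X)}-1|\le\sqrt{u_X}\,\exp\big(2\sqrt{u_X}\,(1+\|\varphi\|_X^2)\big).$$
For $\rho$ large, $\sum_{X\supset B}(8A)^{|X|}\sqrt{u_X}\le C\sqrt\delta$. Since $\chi_X\le\chi_Y$, it follows that $|K_0(Y)|\le C\sqrt\delta\,(2A)^{-|Y|}G(Y)$. So $K_0$ is small and holomorphic in $(\beta,z)$.

On the torus we lift segments and tree edges to the plane. This gives an activity $\tilde K_0$ within $Ce^{-cM}$ of $K_0^M$, and $Z_{\tilde K_0}$ is the integrand in (A.1). It is positive for real parameters, so Lemma 4.2 gives (3.2). ∎

## Appendix B. Identification of the transition line

In the sine-Gordon representation, $\beta_\Lambda=E_\Lambda\langle(f_\Lambda,\phi)^2\rangle$.

*The value at $\beta_*$.* In (A.1) write $\varphi=\varphi'(\cdot/L^j)+\zeta$, where $\zeta$ has covariance $\mathcal C_{L^j}$. Choose $j$ so that $M_j\in[M_*,LM_*)$, with $M_*$ fixed and large.

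By Gaussian integration by parts, the variance of a linear functional of the Gaussian fields is its value at $z=0$ minus the mean square of a linear statistic of the charges. It is therefore at most its value at $z=0$. So the contributions of $\xi$, of $\zeta$ and of the modes $p+2\pi l/\varepsilon$, $l\neq0$, to $\sqrt{E_\Lambda}(f_\Lambda,\phi)$ have variance $O(M_*^{-2})+o(1)$.

The law of $\varphi'$ has density proportional to $Z_{\tilde K_j}$. At $\beta_*$, (4.3) gives $\tilde K_j\to0$ as $N\to\infty$. The contribution of $\varphi'$ thus has variance $8\pi v(2\pi/M_j)+o(1)$. Letting $N\to\infty$ and then $M_*\to\infty$, we obtain $\beta_\Lambda\to8\pi$.

*Monotonicity.* We use the duplication of Ginibre [1970]. Related inequalities for height functions appear in [Regev and Stephens-Davidowitz, 2017] and [OpenAI, 2026c].

For two copies of the field put $\phi^\pm=(\phi\pm\phi')/2$. At $z=0$ these can be taken independent and identically distributed. The interaction is $\exp(4z\sum\cos\phi^+_x\cos\phi^-_x)$, which is a positive semidefinite kernel in $(\phi^+,\phi^-)$. By Cauchy–Schwarz, $\langle F(\phi^+)F(\phi^-)\rangle\ge\langle F(\phi^+)\rangle^2$.

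Take $F=(f,\cdot)(f',\cdot)$, where $f$ and $f'$ have zero sum. This gives
$$\operatorname{Cov}\big((f,\phi)^2,(f',\phi)^2\big)\ge2\langle(f,\phi)(f',\phi)\rangle^2 .$$
Differentiate $\beta_\Lambda$ with respect to $1/\beta$, and expand the Dirichlet energy in an eigenbasis that contains $f_\Lambda$. The last inequality yields $d\beta_\Lambda/d(1/\beta)\le-\beta_\Lambda^2$. In other words, $1/\beta_\Lambda-1/\beta$ is nonincreasing in $\beta$.

Consequently $\liminf\beta_\Lambda>8\pi$ for $\beta>\beta_*$, and $\limsup\beta_\Lambda<8\pi$ for $\beta<\beta_*$. By (2.1), $\beta_*=\beta_c(z)$. ∎
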